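# THE CONTACT PROCESS ABOVE THE LOCAL SURVIVAL THRESHOLD

Claude

*Autonomous unpublished manuscript*

**ABSTRACT:** Run the contact process from one infected vertex on any connected graph of bounded degree. Let $\beta$ be the probability that this vertex is infected at arbitrarily late times. At every infection rate above the local survival threshold, the probability that it is infected at time $t$ is shown to have upper limit exactly $\beta^2$. Along a set of times of upper density one, the process converges in law to a mixture of the empty state and the second lowest extremal invariant measure. This proves, for all graphs of bounded degree, the first of three equalities between critical values conjectured by Pemantle in 1992. Examples show that the other two fail on trees of bounded degree. The main tool is a sharp threshold theorem that requires no symmetry of the graph.

## 1. Introduction

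This paper asks whether an infection that keeps returning to a vertex must be found there, with substantial probability, at some late deterministic times.

Let $G$ be an infinite connected graph with degrees at most $\Delta$ and root $\rho$. In the contact process, each vertex carries *deaths* at rate $1$ and each oriented edge carries *arrows* at rate $\lambda$. These marks form independent Poisson processes. Write $(x,s)\to(y,t)$ if a path that moves forward in time, may follow arrows and avoids deaths joins the two points. Let
$$\xi^A_t=\{y: A\times\{0\}\to(y,t)\},\qquad \xi_t=\xi_t^{\{\rho\}},$$
$$u(t)=\mathbf P(\rho\in\xi_t),\qquad \beta(A)=\mathbf P(\rho\in\xi^A_t\text{ for arbitrarily large }t),\qquad\beta=\beta(\{\rho\}).$$
Monotonicity, the Harris inequality and duality (invariance under time reversal) are used freely; see [Li].

Pemantle [Pe] gave four definitions of the upper critical value:
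$$\begin{aligned}
\lambda_a&=\inf\{\lambda:\beta>0\},\\
\lambda_b&=\inf\{\lambda:\limsup_{t\to\infty} u(t)>0\},\\
\lambda_2&=\inf\{\lambda:\liminf_{t\to\infty} u(t)>0\},\\
\lambda_c&=\inf\{\lambda:\text{complete convergence holds}\}.
\end{aligned}$$
Here complete convergence means that the upper invariant measure is nontrivial and is the limit of $\xi_t$ conditioned to be nonempty. One has $\lambda_a\le\lambda_b\le\lambda_2\le\lambda_c$. Conjecture 1 of [Pe] says that all four agree on every infinite tree.

They agree on $\mathbf Z^d$ by Bezuidenhout and Grimmett [BG], and on homogeneous trees by Zhang [Zh]; see also [SS2]. Those proofs repeat a finite construction in many identical regions of the graph. Huang [Hu] studies local survival on periodic and Galton–Watson trees, where there is similar repetition.

The theory for arbitrary graphs of bounded degree is due to Salzano and Schonmann [SS1, SS3]. They showed that complete convergence need not be monotone in $\lambda$. They introduced the second lowest extremal invariant measure $\nu_r$, under which a finite set $B$ contains an infection with probability $\beta(B)$. They also introduced *partial convergence*, meaning that for finite $A$,
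$$\xi^A_t\Rightarrow\beta(A)\,\nu_r+(1-\beta(A))\,\delta_\emptyset .$$
The main result here is that above $\lambda_a$, partial convergence always holds along long stretches of time.

**Theorem 1.1.** *Let $G$ be any infinite connected graph of bounded degree, and let $\lambda>\lambda_a$. There are $T_j\to\infty$ such that, for all finite $A$ and $B$,*
$$\mathbf P(\xi^A_t\cap B\ne\emptyset)\longrightarrow\beta(A)\beta(B)\qquad\text{as }t\to\infty\text{ through }\bigcup_j[T_j,jT_j].$$
*Moreover, $\beta(A)\beta(B)$ is the upper limit over all times. In particular $\limsup u(t)=\beta^2$, and*
$$\lambda_a=\lambda_b .$$

To my knowledge, even the positivity of this upper limit was not known for general trees of bounded degree. The passage to a subsequence cannot be avoided.

**Proposition 1.2.** *There is a tree of bounded degree with $\lambda_b<\lambda_2$, and one with $\lambda_2<\lambda_c$.*

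These examples are in the spirit of [SS1, SS3] and are included to show that Theorem 1.1 is sharp. Thus, for bounded degrees, exactly one of the three conjectured equalities holds in general. The other two conjectures of [Pe] were disproved in [PS] and [SS3]. I do not treat unbounded degrees or the single value $\lambda=\lambda_a$.

The difficulty is that on a general graph the returns to $\rho$ may be arbitrarily sparse, and each may use a different part of the graph. The only symmetries available are translation, reversal and approximate dilation of time. Sections 2 and 3 use these to show that a small increase of $\lambda$ makes a moderately rare connection likely, unless its rarity is decided near its endpoints. Section 4 finds a deterministic scale $T$ on which a return is likely. Section 5 shows that returns on this scale multiply until they fill a positive fraction of time. Section 6 completes the proofs.

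Several ideas are borrowed. The influence inequality is Keller's extension [Ke] of Talagrand's [Ta]. Such inequalities were applied to the planar contact process by van den Berg [vdB]. Bounding influences by approximate translation resembles an argument in [DKT]. Lemma 5.2 is a continuous-time relative of the derivative bound of Duminil-Copin and Tassion [DT], and the ghost points of Section 5 come from [AB].

## 2. One time slice

It is convenient to vary both rates. Fix $\alpha,\delta>0$ with
$$\delta e^2\le 1/10,\qquad \Delta\alpha e^2\le1/25 .$$
Any ratio $\alpha/\delta$ can be arranged. For $|p|\le2$, let $\mathbf P_p$ have arrow rate $\alpha_p=\alpha e^p$ and death rate $\delta_p=\delta e^{-p}$. Up to the unit of time, this is the contact process with $\lambda=e^{2p}\alpha/\delta$. Configurations are ordered by adding arrows and removing deaths, so $\mathbf P_p$ increases with $p$. Unless stated otherwise, constants $c,C$ depend only on $\Delta,\alpha,\delta$.

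Two facts are used throughout.

*Stretching.* Dilating a time interval by $e^\gamma$ multiplies both rates there by $e^{-\gamma}$. The resulting marks can therefore be coupled between those of $\mathbf P_{p-|\gamma|}$ and $\mathbf P_{p+|\gamma|}$. For example, $u_{p+|\gamma|}(e^\gamma t)\ge u_p(t)$.

*Russo's formula.* For an increasing event $E$ on a finite graph and a bounded time interval,
$$\frac{d}{dp}\mathbf P_p(E)=\alpha_p\sum_e\int\mathbf P_p(\text{a new arrow at }(e,s)\text{ creates }E)\,ds+\delta_p\sum_x\int\mathbf P_p(\text{a new death at }(x,s)\text{ destroys }E)\,ds. \tag{1}$$
By Mecke's formula, the first term is the expected number of *pivotal* arrows, that is, arrows whose removal destroys $E$.

A *slice* consists of all the marks in a time interval $[i-1,i]$, $i\in\mathbf Z$. Let $H(x)=-x\log x-(1-x)\log(1-x)$. Note that
$$|H(x)-H(y)|\le H(|x-y|)\le2\sqrt{|x-y|}. \tag{2}$$

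**Lemma 2.1.** *Let $A,B$ be vertex sets in a finite graph with degrees at most $\Delta$. Let $r=\mathbf P_p(A\times\{0\}\to B\times\{1\})$ and $r'=dr/dp$. If $r>0$, then*
$$H(r)\le C\,r'\,(\log(e/r))^{1/4}.$$

**Proof:** *Suppose first that $r\le1/2$.* A *chain* is a sequence of arrows along a walk, at increasing times. Given a chain from $A$ to $B$, the corresponding path avoids deaths with probability $e^{-\delta_p}$. So such a chain exists with probability at most $e^{\delta_p}r<0.56$. In particular, the distance $D$ from $A$ to $B$ is positive. Following a geodesic gives $r\ge c\,\alpha_p^D/D!$, and hence $D\ge c(\log(1/r))^{3/4}$. Since $H(r)\le2r\log(1/r)$, it suffices to prove $r'\ge Dr/3$.

When the connection occurs, select the connecting path with fewest arrows, breaking ties lexicographically by arrow times. Call its arrows $e_1,\dots,e_n$, so that $n\ge D$. Given this path and the deaths, the other arrows form a Poisson process conditioned on a decreasing event, namely that no better path exists. By the Harris inequality they are dominated by an unconditioned Poisson process.

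Suppose $e_k$ is not pivotal, and take a connecting path that avoids it. Let $e_i$ be the last of $e_1,\dots,e_{k-1}$ that this path uses, with $i=0$ if there is none. Let $e_j$ be the first of $e_{k+1},\dots,e_n$ that it uses, with $j=n+1$ if there is none. In between, it follows a chain of $\ell$ other arrows. Minimality gives $\ell\ge j-i-1\ge1$. So this chain does one of three things:

- it starts at the head of one of $e_{k-\ell},\dots,e_{k-1}$;
- it ends at the tail of one of $e_{k+1},\dots,e_{k+\ell}$;
- it runs from $A$ to $B$.

The expected number of chains of length $\ell$ with a given first or last vertex is at most $(\Delta\alpha_p)^\ell$. So $e_k$ fails to be pivotal with conditional probability at most $2\sum_\ell\ell\,25^{-\ell}+0.56<2/3$. By (1), $r'\ge Dr/3$.

*Now suppose that $r\ge1/2$.* Write $\operatorname{Ent}\phi=\mathbf E[\phi\log\phi]-\mathbf E\phi\log\mathbf E\phi$. Let $\phi\ge0$ be a monotone function of a Poisson process on $[0,1]$ of rate $\mu\le1$, with $\sup\phi\le C_0\mathbf E\phi$. Then
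$$\operatorname{Ent}\phi\le\frac{\operatorname{Var}\phi}{\mathbf E\phi}\le C_0\,\mathbf E|\phi-\phi(\emptyset)|\le2C_0\Big|\mu\frac{d}{d\mu}\mathbf E\phi\Big|. \tag{3}$$
For the last inequality, let $N$ be the number of points and $\phi_k=\mathbf E(\phi\mid N=k)$. Then
$$\mathbf E|\phi-\phi(\emptyset)|=\sum_k\mathbf P(N>k)|\phi_{k+1}-\phi_k|,\qquad \frac{d}{d\mu}\mathbf E\phi=\sum_k\mathbf P(N=k)(\phi_{k+1}-\phi_k),$$
and $\mathbf P(N>k)\le2\mu\,\mathbf P(N=k)$.

Let $F$ be the event that the connection fails, and let $\mathcal D$ denote the deaths. Then
$$(1-r)\log\frac1{1-r}=\operatorname{Ent}1_F=\mathbf E\operatorname{Ent}(1_F\mid\mathcal D)+\operatorname{Ent}\mathbf P(F\mid\mathcal D).$$
Apply subadditivity of entropy, over oriented edges in the first term and over vertices in the second. Each resulting one-coordinate function $\phi$ satisfies the hypothesis of (3).

For an edge, $\phi$ is decreasing, so $\sup\phi=\phi(\emptyset)\le e^{\alpha_p}\mathbf E\phi$.

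For a vertex $x$, let $\phi^*$ be the probability, given the deaths elsewhere, that no connecting path avoids $x$. Then $\phi\le\phi^*$. No connecting path can use $x$ if $x$ has a death and no incoming or outgoing arrows. Hence $\mathbf E\phi\ge(1-e^{-\delta_p})e^{-2\Delta\alpha_p}\phi^*$.

Summing (3) over all coordinates gives $H(r)\le2(1-r)\log\frac1{1-r}\le Cr'$. $\Box$

If $A$ and $B$ are random, put $I=\mathbf Er'$ and $J=\mathbf EH(r)$. By (2), the values $r<J^2/16$ contribute at most $J/2$ to $J$. The lemma therefore gives
$$J\le C\,I\,(\log(e/J))^{1/4},\qquad\text{and in particular}\qquad I\ge cJ^2. \tag{4}$$

## 3. A sharp threshold

The idea of this section is as follows. Regard a connection event as a function of the slices. A slight stretch of time near the endpoints translates all the middle slices. Neighboring middle slices thus have nearly equal influence, and none can dominate. This forces a sharp threshold.

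The inequality needed is the following one [Ke, Section 3.2]. Let $E$ be an event determined by finitely many independent variables in standard Borel spaces. Let $r_i$ be its conditional probability given all variables except the $i$th, and let $J_i=\mathbf EH(r_i)$. Then, with an absolute constant $C$,
$$\mathbf P(E)(1-\mathbf P(E))\le C\sum_i\frac{J_i}{\log(e/J_i)}. \tag{5}$$
It is stated in [Ke] for uniform variables on $[0,1]$, which can represent any such variables.

Set
$$g(a)=\exp\big(-(\log a)^{2/3}\big),\qquad\varepsilon(a)=(\log a)^{-1/25},$$
and let $\mathcal F_a$ be generated by the marks in $[0,a]$.

**Theorem 3.1.** *There is $a_0$ such that the following holds for all integers $a\ge a_0$, all $p\in[0,1]$, all graphs with degrees at most $\Delta$, and all finite $A,B$. Consider either of two cases.*

*(i) $E=E^+=\{A\times\{0\}\to B\times\{n\}\}$ for an integer $n\ge3a$, and $\mathcal G$ is generated by the marks in $[0,a]\cup[n-a,n]$.*

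*(ii) $E=\{A\times\{0\}\to\{\rho\}\times[s,t]\}$ with $s\ge2a$, the event $E^+$ is the same with $[s-a,t+a]$ in place of $[s,t]$, and $\mathcal G=\mathcal F_a$.*

*Then*
$$\mathbf P_{p+\varepsilon(a)}(E^+)\ \ge\ \mathbf P_p\big(\mathbf P_p(E\mid\mathcal G)\ge g(a)\big)-\varepsilon(a).$$

**Proof:** Write $g=g(a)$ and $\varepsilon=\varepsilon(a)$, and put
$$b=\lceil a^{1/2}\rceil,\qquad m=\lceil a^{1/4}\rceil,\qquad\gamma=2m/b .$$
For $0\le k\le b$, let $E_k=E$ in case (i). In case (ii), let $E_k$ be the event that $\rho\in\xi^A_i$ for some integer $i\in[s-km,\,t+1+km]$. Then $E_k\subset E^+$. Also $\mathbf P_p(E_0\mid\mathcal G)\ge\frac12\mathbf P_p(E\mid\mathcal G)$, since an infection lasts to the next integer time with probability at least $1/2$. By exhaustion with finite subgraphs, it suffices to show on a finite graph that
$$\mathbf P_{p+\varepsilon}(E^+)\ge\pi-\varepsilon,\qquad\text{where }\ \pi=\mathbf P_p\big(\mathbf P_p(E_0\mid\mathcal G)\ge g/4\big).$$
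All integrals below are over $q\in[p,p+\varepsilon]$.

*Choosing the event and the conditioning.* The numbers $\mathbf P_q(E_k)$ lie in $[0,1]$ and increase in both $q$ and $k$. So there is $k\in[1,b-1]$ with
$$\int\big[\mathbf P_{q+\gamma}(E_{k+1})-\mathbf P_{q-\gamma}(E_{k-1})\big]\,dq\le Ca^{-1/4}. \tag{6}$$
Fix this $k$.

For $\ell\in\{0,b,2b,\dots\}$ with $\ell+b\le a$, define $\mathcal G_\ell$ like $\mathcal G$, with $\ell$ in place of $a$. Call the remaining slices *free*. Call a free slice *marginal* if it lies in $[\ell,\ell+b]$ or, in case (i), in $[n-\ell-b,n-\ell]$.

Let $r_i$ be the $\mathbf P_q$-probability of $E_k$ given all slices except the $i$th. Let $r_i'$ be its derivative in the parameter of that slice. Either $r_i$ is identically $1$, or it has the form in Lemma 2.1. For free $i$ put
$$Z=\mathbf P_q(E_k\mid\mathcal G_\ell),\qquad I_i=\mathbf E_q(r_i'\mid\mathcal G_\ell),\qquad J_i=\mathbf E_q(H(r_i)\mid\mathcal G_\ell).$$
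Each pair $I_i,J_i$ satisfies (4). With the marks of $\mathcal G_\ell$ held fixed, the derivative of $Z$ in $q$ is $Z'=\sum_{\rm free}I_i$.

We have $\int\sum_i\mathbf E_qr_i'\,dq\le1$, and different values of $\ell$ have disjoint sets of marginal slices. So we can fix $\ell$ with
$$\int\mathbf E_q\sum_{\rm marginal}I_i\,dq\le Ca^{-1/2}. \tag{7}$$

Let $Z^\pm$ be the conditional probability of $E_{k\pm1}$ given $\mathcal G_\ell$ when the free slices have parameter $q\pm\gamma$. By monotonicity, $\mathbf E_q(Z^+-Z^-)$ is at most the integrand in (6). Call the marks of $\mathcal G_\ell$ *good for $q$* if
$$Z^+-Z^-\le a^{-1/8}\qquad\text{and}\qquad\sum_{\rm marginal}I_i\le a^{-1/4}.$$
By (6), (7) and Markov's inequality,
$$\int\mathbf P_q(\text{not good})\,dq\le Ca^{-1/8}. \tag{8}$$

*The derivative.* I claim that for good marks,
$$Z'\ge c(\log a)^{3/4}\,Z(1-Z). \tag{9}$$
Let $\vartheta=a^{-1/20}$. If every free slice has $J_i\le\vartheta$, then (9) follows from (4) and (5). Suppose instead that $J_i>\vartheta$ for some $i$. This slice is not marginal, because marginal slices have $J_i\le Ca^{-1/8}$ by (4).

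For $0\le j\le m$, change time as follows. Map $[\ell,\ell+b+j]$ affinely onto $[\ell,\ell+b]$, and translate later times by $-j$. In case (i), finish by mapping $[n-\ell-b+j,\,n-\ell]$ affinely onto $[n-\ell-b,\,n-\ell]$. The marks of $\mathcal G_\ell$ stay fixed. Slice $i+j$ becomes slice $i$, and all dilation factors lie in $[e^{-\gamma},e^\gamma]$. The event $E_k$ becomes an event between $E_{k-1}$ and $E_{k+1}$.

By stretching, given $\mathcal G_\ell$ we can couple $r_i$ and a copy of $r_{i+j}$ so that both lie in $[r^-,r^+]$. Here $r^\pm$ is the probability of $E_{k\pm1}$ given all slices but the $i$th, when slice $i$ has parameter $q$ and the other free slices have parameter $q\pm\gamma$. Since $\mathbf E(r^+-r^-\mid\mathcal G_\ell)\le Z^+-Z^-$, inequality (2) gives
$$|J_{i+j}-J_i|\le2a^{-1/16}\le\vartheta/2 .$$
By (4), $I_{i+j}\ge c\vartheta^2$ for $0\le j\le m$. So $Z'\ge cm\vartheta^2\ge ca^{3/20}$, which proves (9).

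*Integration.* Let $x=g^2$. Let $\psi(z)=\log(z/(1-z))$ on $[x,1-x]$, extended continuously by constants. The variable $Z$ increases with $q$ and with the marks of $\mathcal G_\ell$. Thus $\mathbf E_q\psi(Z)$ is nondecreasing in $q$, and by Fatou's lemma its derivative is almost everywhere at least
$$\mathbf E_q\Big[\frac{Z'}{Z(1-Z)};\ x<Z<1-x\Big].$$
Its total increase is at most $4(\log a)^{2/3}$. So (8) and (9) give
$$\int\mathbf P_q(x<Z<1-x)\,dq\le C(\log a)^{-1/12}.$$
Since $2/25<1/12$, for large $a$ some $q\in[p,p+\varepsilon]$ has $\mathbf P_q(x<Z<1-x)\le\varepsilon/2$.

For this $q$ let $Y=\mathbf P_q(E_k\mid\mathcal G)$. Monotonicity gives $\mathbf P_q(Y\ge g/4)\ge\pi$. Since $Z=\mathbf E_q(Y\mid\mathcal G_\ell)$, we have $\mathbf P_q(Y\ge g/4,\ Z\le x)\le4g$. Therefore
$$\mathbf P_{p+\varepsilon}(E^+)\ge\mathbf E_qZ\ge(1-x)(\pi-4g-\varepsilon/2)\ge\pi-\varepsilon .\qquad\Box$$

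## 4. Returns on one scale

Let $R=\{t:\rho\in\xi_t\}$ and $Q_p(W)=\mathbf P_p(R\cap W\ne\emptyset)$. A priori, $R$ could be unbounded with positive probability even though $Q_0([T,2T])\to0$. This section shows that after a small increase of the parameter, some deterministic scales carry a return with probability bounded below.

**Proposition 4.1.** *Suppose $\beta_0=\mathbf P_0(R\text{ is unbounded})>0$. For each $\kappa\in(0,1)$ there are arbitrarily large $T$ with $Q_\kappa([T,6T])\ge\beta_0/2$.*

The proof passes from one window to the next by means of a lemma.

**Lemma 4.2.** *Let $a$ be a large integer, $a\le b\le t_1\le t_2$, and $p\in[0,1]$. If $Q_0([t_1,t_2])\ge\sqrt{g(a)}$, then*
$$Q_{p+\varepsilon(a)}([t_1,3t_2])\ge Q_p([a,b])-2\varepsilon(a).$$

**Proof:** With probability at least $Q_p([a,b])-\sqrt{g(a)}$, the conditional probability given $\mathcal F_a$ of a return in $[a,b]$ is at least $\sqrt{g(a)}$. In that case, restarting at the first such return gives conditional probability at least $g(a)$ for a return in $[t_1+a,\,t_2+b]$. Apply Theorem 3.1(ii). $\Box$

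**Proof of Proposition 4.1:** Take a large integer $a_1$, then $b_1$ with $Q_0([a_1,b_1])\ge3\beta_0/4$, and put $p_1=0$. Given $a_i,b_i,p_i$, set
$$g_i=\sqrt{g(a_i)},\qquad p_{i+1}=p_i+\varepsilon(a_i).$$

If some $T\ge b_i$ has $Q_0([T,2T])\ge g_i$, apply Lemma 4.2 to $[T,2T]$ and stop.

Otherwise let $a_{i+1}=\lceil\max(b_i,a_i^2)\rceil$. Let $t$ be the least of $2a_{i+1},4a_{i+1},\dots$ with $Q_0([a_{i+1},t])\ge g_i$; it exists because $g_i<\beta_0$. Put $b_{i+1}=3t$. Lemma 4.2 gives
$$Q_{p_{i+1}}([a_{i+1},b_{i+1}])\ge Q_{p_i}([a_i,b_i])-2\varepsilon(a_i).$$
In this case every window $[T,2T]$ with $T\ge b_i$ has $Q_0$-probability less than $g_i$. Cover $[b_i,a_{i+1}]$ and $[t/2,3t]$ by such windows, and use the minimality of $t$ on $[a_{i+1},t/2]$. This gives
$$Q_0([b_i,b_{i+1}])\le C\,g_i\log a_i .$$

Since $\log a_i\ge2^{i-1}\log a_1$, these bounds are summable. If the procedure never stopped, $R$ would be $\mathbf P_0$-almost surely bounded, by Borel–Cantelli. So it stops. For large $a_1$ we have $\sum_i\varepsilon(a_i)\le\min(\kappa,\beta_0/8)$. The final window $[T,6T]$ therefore has the required property, and $T\ge a_1$. $\Box$

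## 5. Returns at one time

In this section the graph is finite, with degrees at most $\Delta$. Constants may also depend on the numbers $c_0$ and $\kappa$ in the next statement, but not on the graph.

**Proposition 5.1.** *Let $c_0>0$, $\kappa\in(0,1/20]$ and $p\in[0,1/2]$. If $T$ is sufficiently large and $Q_p([T,e^\kappa T])\ge c_0$, then $u_{p+7\kappa}(n)\ge c_0^2/8$ for some $n\ge T$.*

Roughly, each return starts a new infection, which makes several returns of its own. The number of returns then grows geometrically until infections started at different times begin to collide. By duality, frequent collisions force $u$ to be large. Two lemmas make this precise. The first allows a restart from an independent copy of the return set.

**Lemma 5.2.** *Let $Y\subset\{\rho\}\times[0,L]$ be a random finite set, independent of the marks. Put $\Phi_q(S)=\mathbf P_q(\{\rho\}\times S\to Y)$ for deterministic $S$, and $M(q)=\Phi_q(\{0\})$. For $q,\eta\in[0,1]$,*
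$$M(q+\eta)\ge\frac\eta2\,\mathbf E_q\Phi_q(R).$$

**Proof:** Let $\omega,\omega'$ be independent with law $\mathbf P_q$. Let $\omega^s$ use the marks of $\omega'$ up to time $s$ and those of $\omega$ afterwards. Each $\omega^s$ has law $\mathbf P_q$. Let $\chi(s)$ be the indicator that $(\rho,0)\to Y$ in $\omega^s$.

If $s\in R(\omega')$ and $(\rho,s)\to Y$ in $\omega$, then $\chi(s)=1$. So $\mathbf E_q\Phi_q(R)$ is at most $\mathbf E\chi(0)$ plus the expected number of upward jumps of $\chi$. Such a jump occurs only when $\omega^s$ gains an arrow of $\omega'$ or loses a death of $\omega$. By Mecke's formula, the expected numbers of these two kinds of jump are the two terms of (1). Hence
$$\mathbf E_q\Phi_q(R)\le M(q)+M'(q).$$
The left side increases with $q$. Integrate over $[q,q+\eta]$. $\Box$

The second lemma bounds collisions. Take two independent processes with parameter $q$, started from $(\rho,0)$ and $(\rho,d)$. Let $w_q(d)$ be the probability that they share an infected vertex at some time in $[d,d+L]$. Let $U(q)=\int_0^{3L}u_q(t)\,dt$.

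**Lemma 5.3.** $\displaystyle\int_0^Lw_q(s)\,ds\le U(q)+2U'(q)$.

**Proof:** Let $\xi,\xi'$ be independent processes started from $(\rho,0)$. Put
$$\Lambda(s,s')=\alpha_q\,\mathbf E_q\big[\#\{(x,y)\in\xi_s\times\xi'_{s'}:x\sim y\};\ \xi_s\cap\xi'_{s'}=\emptyset\big].$$
By duality, the first term of (1) for $u_q(t)$ is $\int_0^t\Lambda(s,t-s)\,ds$. So the integral of $\Lambda$ over $\{s+s'\le3L\}$ is at most $U'(q)$.

The two processes defining $w_q(d)$ first meet either at time $d$, or when one sends an arrow into the other. Thus
$$w_q(d)\le u_q(d)+2\int_0^L\Lambda(d+s,s)\,ds .$$
Integrate over $d\in[0,L]$. $\Box$

**Proof of Proposition 5.1:** Put
$$a=\lfloor\sqrt T\rfloor,\quad K=\lceil e^{\sqrt{\log T}}\rceil,\quad k=\lceil2\sqrt{\log T}\rceil,\quad L=2(k+1)T,\quad\eta=\frac{\kappa}{2k}.$$

*Step 1: aiming a return.* With probability at least $c_0/2$, the $\mathbf P_p$-conditional probability given $\mathcal F_a$ of a return in $[T,e^\kappa T]$ is at least $c_0/2$. Let $\sigma$ be the first such return. Stretch time after $a$ by $e^\gamma$, with $\gamma$ independent and uniform on $[-2\kappa,2\kappa]$. Given $\sigma$, the new return time $a+(\sigma-a)e^\gamma$ has density at least $1/T$ throughout $[T,e^\kappa T]$. So for every $q\ge p+2\kappa$, with $\mathbf P_q$-probability at least $c_0/2$,
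$$\mathbf P_q(R\cap W\ne\emptyset\mid\mathcal F_a)\ge\frac{c_0|W|}{2T}\qquad\text{for all intervals }W\subset[T,e^\kappa T]. \tag{10}$$

*Step 2: many separated returns.* Let $N=\lceil8K/c_0\rceil$. Cut $[T,e^\kappa T]$ into $2N$ equal intervals, keep every other one, and enlarge each kept interval by $a$ at both ends. The enlarged intervals are at least $cT/K$ apart.

Since $c/K\ge g(a)$, (10) and Theorem 3.1(ii) show that each enlarged interval meets $R$ with $\mathbf P_{p+3\kappa}$-probability at least $c_0/4$. So with probability at least $c_0/8$, at least $c_0N/8\ge K$ of them meet $R$.

On this event select $K$ returns from different intervals. Multiply them all by $e^\gamma$, with $\gamma$ independent and uniform on $[0,\kappa]$, and call the resulting set $\Sigma$. Off this event let $\Sigma=\emptyset$. Then $\Sigma\subset[0,2T]$. By stretching, $\Sigma$ can be coupled inside $R$ under $\mathbf P_q$ for any $q\ge p+4\kappa$. Given $\Sigma\neq\emptyset$, the distance between any two of its points has density at most $CK/T$. Hence for every $w\ge0$,
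$$\mathbf E\Big[\sum_{s<s'\text{ in }\Sigma}w(s'-s)\ \Big|\ \Sigma\ne\emptyset\Big]\le\frac{CK^3}{T}\int_0^Lw. \tag{11}$$

*Step 3: multiplication.* Put
$$x_j=\tfrac14(c_0\eta/32)^j,\qquad y=K^{-4}x_k=\exp\big(-O(\sqrt{\log T}\,\log\log T)\big).$$
I claim that
$$U(p+5\kappa)>Ty. \tag{12}$$
Suppose not.

Place independent *ghost points* on $\{\rho\}\times[0,\infty)$ at Poisson rate $h$. Let $L_j=1+2jT$, and let
$$M_j(q,h)=\mathbf E_q\big[1-\exp(-h\,|R\cap[0,L_j]|)\big]$$
be the probability that $(\rho,0)$ reaches a ghost point by time $L_j$. With $p_j=p+4\kappa+2j\eta$, we show by induction that
$$M_j(p_j,K^{-j})\ge x_j\qquad(0\le j\le k). \tag{13}$$
For $j=0$ the left side is at least $e^{-1/10}(1-e^{-1})>1/4$.

Assume (13) for some $j<k$. Since (12) fails, there is $q\in[p_j,p_j+\eta]$ with $U'(q)\le Ty/\eta$. By concavity and continuity in $h$, there is $h\le K^{-j-1}$ with $M_j(q,h)=x_j/K$. Let $D_s$ be the event that $(\rho,s)$ reaches a ghost point by time $s+L_j$. It has probability $x_j/K$.

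Until they share a vertex, the infections from $(\rho,s)$ and $(\rho,s')$ use disjoint deaths, outgoing arrows and ghost points. They can therefore be coupled with an independent pair up to that time. For $s<s'$ this gives
$$\mathbf P_q(D_s\cap D_{s'})\le(x_j/K)^2+w_q(s'-s).$$

In Lemma 5.2, take $Y$ to be the ghost points up to time $L_{j+1}$. Bonferroni's inequality, (11) and Lemma 5.3 give
$$\mathbf E[\Phi_q(\Sigma)\mid\Sigma\ne\emptyset]\ \ge\ x_j-\frac{x_j^2}2-\frac{CK^3y}{\eta}\ \ge\ \frac{x_j}2 .$$
The last inequality holds because $K^3y\le x_j/K$ and $K\eta\to\infty$. Lemma 5.2 now yields
$$M_{j+1}(q+\eta,h)\ge\frac\eta2\cdot\frac{c_0}8\cdot\frac{x_j}2=x_{j+1},$$
and (13) for $j+1$ follows by monotonicity.

At $j=k$, (13) gives $x_k\le K^{-k}L\le L/T^2$. This is false for large $T$, since $x_k=T^{-o(1)}$. So (12) holds.

*Step 4: a fixed time.* By (12), some $t_0\in[Ty/2,3L]$ has $u_{p+5\kappa}(t_0)\ge y/(12(k+1))$. By stretching,
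$$u_{p+6\kappa}(t)\ge\frac{y}{12(k+1)}\qquad\text{for }t\in[t_0,e^\kappa t_0]. \tag{14}$$
Let $\ell=\kappa\min(t_0,T)/4$ and $W=[T,T+\ell]$. Choose an integer $n$ with
$$2T+2\ell+t_0\le n\le2T+e^\kappa t_0 .$$

Work under $\mathbf P_{p+6\kappa}$. Let $\sigma$ be the first return in $W$ of the process from $(\rho,0)$. Let $\sigma'$ be the same for the dual process from $(\rho,n)$, measured in reversed time. If both exist, then $n-\sigma-\sigma'\in[t_0,e^\kappa t_0]$. By the strong Markov property in each direction, the marks between $\sigma$ and $n-\sigma'$ are fresh, so (14) applies to them.

Let $\mathcal G$ be as in Theorem 3.1(i). With probability at least $c_0^2/4$, both (10) and its time reversal hold. In that case
$$\mathbf P_{p+6\kappa}(\rho\in\xi_n\mid\mathcal G)\ge\Big(\frac{c_0\ell}{2T}\Big)^2\frac y{12(k+1)}\ge\frac{cy^3}{k}\ge g(a).$$
Theorem 3.1(i) gives $u_{p+7\kappa}(n)\ge c_0^2/4-\varepsilon(a)\ge c_0^2/8$. $\Box$

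## 6. Proof of Theorem 1.1 and examples

**Proof of Theorem 1.1:** First, at every infection rate,
$$\limsup_{t\to\infty}\mathbf P(\xi^A_t\cap B\ne\emptyset)\le\beta(A)\beta(B). \tag{15}$$
To see this, extend the marks to all real times. Call a process *recurrent* if it infects $\rho$ at arbitrarily late times. A process that is not recurrent almost surely leaves each finite set for good. So, up to probability $o(1)$, the event $A\times\{0\}\to B\times\{t\}$ requires recurrence of both the process from $A\times\{0\}$ and the dual process from $B\times\{t\}$. Each of these two events can be approximated by an event depending on a bounded time interval next to its starting time. They are therefore asymptotically independent, which gives (15).

Now fix $\lambda>\lambda_a$. Choose $\alpha,\delta$ as in Section 2 so that $\alpha/\delta>\lambda_a$ and $\lambda=e^{22\kappa}\alpha/\delta$ for some $\kappa\in(0,1/22]$. Then $\beta_0>0$, and $\mathbf P_{11\kappa}$ is the process of interest. The change of time unit does not affect the theorem.

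*A positive lower bound.* Each window $[T,6T]$ from Proposition 4.1 is covered by $\lceil2/\kappa\rceil$ windows of the form $[T',e^\kappa T']$. So with $c_0=\beta_0/(4\lceil2/\kappa\rceil)$, there are arbitrarily large $T'$ such that $Q_\kappa([T',e^\kappa T'])\ge c_0$ on some finite subgraph. By Proposition 5.1 and stretching, there are arbitrarily large $n$ with $u_{9\kappa}\ge c_0^2/8$ on $[n,e^\kappa n]$.

We have $u(s+t)\ge u(s)u(t)$, and consecutive intervals $[mn,me^\kappa n]$ overlap once $m\ge1/\kappa$. So for each $M>2$ there is $c_M>0$ such that
$$u_{9\kappa}\ge c_M\ \text{ on }[N,MN]\qquad\text{for arbitrarily large }N. \tag{16}$$

*The sharp lower bound.* Fix $M$ and $\zeta>0$. By Lévy's zero-one law, some finite set $F$ has $\mathbf P_0$-probability of recurrence at least $1-\zeta$. Choose an integer $a\ge a_0$ with $g(a)\le c_M/4$ and $\varepsilon(a)\le\min(\kappa,\zeta)$. Then choose $b$ with
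$$\mathbf P_0\big(F\times\{0\}\to\{\rho\}\times[a,b]\big)\ge1-2\zeta .$$
Under $\mathbf P_{9\kappa}$, the conditional probability of this event given $\mathcal F_a$ is at least $1/2$, except with probability at most $4\zeta$. The same holds in reversed time.

Let $N$ be as in (16) and large, and let $n\in[N+2b,MN]$ be an integer. Join a forward and a backward visit to $\rho$ by means of (16), as in Step 4 above. With probability at least $1-8\zeta$,
$$\mathbf P_{9\kappa}\big(F\times\{0\}\to F\times\{n\}\mid\mathcal G\big)\ge c_M/4 .$$
Theorem 3.1(i), followed by a small stretch to reach noninteger times, gives
$$\mathbf P_{11\kappa}\big(F\times\{0\}\to F\times\{t\}\big)\ge1-9\zeta\qquad\text{for }t\in[N+2b+1,MN]. \tag{17}$$

A recurrent process almost surely infects all of $F$ simultaneously at some time. So given finite $A$ and $B$, there is $S$ such that under $\mathbf P_{11\kappa}$ the processes from $A$ and $B$ do this by time $S$ with probabilities at least $(1-\zeta)\beta(A)$ and $(1-\zeta)\beta(B)$. Use this forward from $A\times\{0\}$ and backward from $B\times\{t\}$, and use (17) in between. For large $N$ and all $t\in[2N,MN]$,
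$$\mathbf P_{11\kappa}(\xi^A_t\cap B\ne\emptyset)\ge(1-11\zeta)\,\beta(A)\beta(B).$$

Finally take $M=2j$ and $\zeta=1/j$. Choose $N\ge j$ large enough to serve all $A,B$ in the ball of radius $j$ about $\rho$, and put $T_j=2N$. Together with (15), this proves the convergence and identifies the upper limit. In particular $\limsup u(t)>0$ for every $\lambda>\lambda_a$, so $\lambda_b=\lambda_a$. $\Box$

The two examples below prove Proposition 1.2. Let $\mathbf T_d$ be the tree with all degrees equal to $d+1$. For $d>16$, Theorem 2.2 of [Pe] gives
$$\lambda_1(\mathbf T_d)<\frac1{d-1},\qquad\frac1{2\sqrt d}\le\lambda_a(\mathbf T_d)\le\lambda_2(\mathbf T_d)\le\frac4{\sqrt d-4},$$
where $\lambda_1$ is the threshold for global survival. Fix $d=10^3$ and $D=10^5$, so that
$$\frac1{d-1}<\frac1{2\sqrt{D+1}}<\frac4{\sqrt D-4}<\frac1{2\sqrt d}.$$

**EXAMPLE** ($\lambda_b<\lambda_2$)

Choose $\lambda_-<\lambda_+$ strictly between $4/(\sqrt D-4)$ and $1/(2\sqrt d)$. The tree will be $\mathbf T_d$ with finite reservoirs of infection attached along very sparse spheres.

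First, attaching finitely many finite trees to $\mathbf T_d$ leaves $\beta=0$ at $\lambda_+$. Let $F$ consist of the attached trees and a ball about $\rho$ containing their points of attachment. With $|x|$ the distance from $\rho$, use the weight of [Pe] outside $F$:
$$W_t=\sum_{x\in\xi_t\setminus F}d^{-|x|/2}.$$
Its drift is at most $-(1-2\lambda_+\sqrt d)W_t+C$, where constants now depend on $F$. So $\mathbf EW_t$ is bounded, and $\liminf W_t<\infty$ almost surely.

For an infection started at $x\notin F$, the total weight is a supermartingale until $F$ is reached. So it reaches $F$ with probability at most $Cd^{-|x|/2}$. This probability is also bounded away from $1$, because $x$ may recover before transmitting. Given $\xi_t$, consider the event that no infection from outside $F$ ever reaches $F$ and every infected vertex of $F$ recovers before transmitting. By the Harris inequality it has probability at least $ce^{-CW_t}$. Lévy's zero-one law gives $\beta=0$, and hence $u(t)\to0$.

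Now start from $S_0=\mathbf T_d$. Given $S_{j-1}$, choose $t_j\ge j$ such that $u(t_j)<1/j$ on $S_{j-1}$ at $\lambda_+$. Choose $r_j>r_{j-1}$ so large that at this rate, on any graph with degrees at most $D+2$, the infection travels distance $r_j$ by time $t_j$ with probability less than $1/j$. Form $S_j$ by joining each vertex of $\mathbf T_d$ at distance $r_j$ from $\rho$ to the center of its own copy of a ball of radius $m_j$ in $\mathbf T_D$.

If $m_j$ were infinite, the process at $\lambda_-$ would be recurrent with probability at least some $c>0$ independent of $j$. It need only reach distance $r_j$ in $\mathbf T_d$, cross one edge, and survive locally in $\mathbf T_D$. So we can choose a finite $m_j$ for which $\rho$ is infected after time $j$ with probability at least $c/2$.

The tree $\bigcup_jS_j$ has bounded degree. At $\lambda_-$ it has $\beta\ge c/2$, while at $\lambda_+$ it has $u(t_j)\le2/j$. By Theorem 1.1,
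$$\lambda_a=\lambda_b\le\lambda_-<\lambda_+\le\lambda_2 .$$

**EXAMPLE** ($\lambda_2<\lambda_c$)

This is a graph of the kind studied in [SS1, SS3]. Join the roots of $\mathbf T_d$ and $\mathbf T_D$ by an edge. The result contains $\mathbf T_D$ and embeds in $\mathbf T_{D+1}$, so
$$\frac1{2\sqrt{D+1}}\le\lambda_a\le\lambda_2\le\frac4{\sqrt D-4}.$$

For $\lambda_a\le\lambda<1/(2\sqrt d)$, the process on $\mathbf T_d$ survives globally but not locally. So from some vertex of $\mathbf T_d$ it can survive without ever reaching the joining edge. The survival probability $\theta$ on the joined tree therefore exceeds $\beta$. Complete convergence and duality would give $u(t)\to\theta^2$, contrary to (15). Hence $\lambda_c\ge1/(2\sqrt d)>\lambda_2$. $\Box$
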